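# A gap theorem for heat semigroup gradient inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spaces whose heat semigroup satisfies $|\nabla P_tf|^2\le K^2P_t|\nabla f|^2$ for small $t$. We show that such a space of dimension at most $n$ is rectifiable whenever $K$ lies below a threshold $K_n>1$, and that the optimal threshold is $K_n=1+\frac4{3n}+o(\frac1n)$. The Heisenberg groups are asymptotically extremal. No curvature bound, volume doubling or Poincaré inequality is assumed.

## 1. Introduction

### 1.1. Two examples

This paper concerns the inequality
$$|\nabla P_tf|^2\le K^2\,P_t|\nabla f|^2,\qquad 0<t\le t_0, \tag{G}$$
where $P_t=e^{t\Delta/2}$ is a heat semigroup and $K\ge1$. Two examples suggest that the size of $K$ carries geometric information.

**Example 1.1.** On $\mathbb R^n$, derivatives commute with $P_t$, so (G) holds with $K=1$. On a complete Riemannian manifold with Ricci curvature bounded below, Bakry's gradient estimate gives (G) for every $K>1$, provided $t_0$ is small.

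**Example 1.2.** Let $n$ be even and let $J$ be the standard complex structure on $\mathbb R^n$. The Heisenberg group $\mathbb H_{n/2}$ is $\mathbb R^n\times\mathbb R$ with the orthonormal horizontal fields
$$X_i=\partial_{x_i}+n^{-1/2}(Jx)_i\,\partial_z,\qquad \Delta=\textstyle\sum X_i^2 .$$
(The factor $n^{-1/2}$ only rescales $z$.) Here (G) again holds. However, the computation in Eldredge's dissertation [11, §5.4] shows that
$$K^2\ge\frac{3n+10}{3n+2},$$
however small $t_0$ is. The Hausdorff dimension is $n+2$, and no set of positive measure is bi-Lipschitz to a subset of a Euclidean space.

So the best constant jumps at $t=0$ in the second example and does not in the first. We shall prove that it jumps on *every* finite-dimensional space that is not rectifiable, and that to first order in $1/n$ the jump is at least the one found by Eldredge.

### 1.2. Diffusion spaces

We use the usual setting for synthetic curvature bounds; compare [1].

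**Definition 1.3.** A **diffusion space** consists of a complete separable length space $(X,d)$, a Borel measure $m$ of full support that is finite on balls, and a conservative, strongly local, symmetric Dirichlet form $\int\langle\nabla f,\nabla g\rangle\,dm$ with domain $\mathcal F$ and generator $\Delta$. We require $d$ to be intrinsic:

- every 1-Lipschitz $f$ of bounded support lies in $\mathcal F$ and has $|\nabla f|\le1$;
- every $f\in\mathcal F$ with $|\nabla f|\le1$ has a 1-Lipschitz version.

By locality, $\nabla$ extends to Lipschitz functions. A bound on $|\nabla f|$ in an open set bounds the local Lipschitz constant of $f$ there.

**Definition 1.4.** $X$ has **dimension at most $n$** if every Gram matrix $(\langle\nabla f_i,\nabla f_j\rangle)$, with $f_i\in\mathcal F$, has rank at most $n$ almost everywhere. $X$ is **rectifiable** if, up to a null set, it is a countable union of Borel sets $E$, each bi-Lipschitz to a subset of some $\mathbb R^\ell$ and satisfying $m|_E\ll\mathcal H^\ell$.

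This dimension is the martingale dimension [15]. It equals $n$ in both examples. Under (G) it never exceeds the Hausdorff dimension (Lemma 2.3).

### 1.3. Statement of results

**Theorem 1.5.** *There are numbers $\delta_n>0$, with $\delta_n=\frac8{3n}\big(1-O(n^{-1/27})\big)$, such that the following holds. If a diffusion space of dimension at most $n$ satisfies (G) for all $f\in\mathcal F$, with some $t_0>0$ and $K^2\le1+\delta_n$, then it is rectifiable.*

**Theorem 1.6.** *Let $K_n$ be the infimum of the constants $K$ for which (G) holds on some non-rectifiable diffusion space of dimension at most $n$. Then $K_n>1$ for all $n$, and*
$$K_n=1+\frac4{3n}+o\Big(\frac1n\Big).$$
*The same is true with Hausdorff dimension in place of dimension.*

By Jensen's inequality, Theorem 1.5 also applies to the stronger estimate $|\nabla P_tf|\le KP_t|\nabla f|$ studied in [11]. We claim sharpness only for (G).

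### 1.4. Previous work

Driver and Melcher [10] proved (G) on $\mathbb H_1$ and observed the jump at $t=0$. The first-power estimate is due to H.-Q. Li [17] on $\mathbb H_1$ (see also [2]), to Eldredge [11, 12] and Hu and Li [16] on H-type groups, and to Baudoin and Yang [5] on all Carnot groups. The last paper also treats branching spaces and characterizes the estimate, with an unspecified constant, under volume doubling. Lower bounds for $K$ on Carnot groups follow from [4]. Stefani [19] studied (G) as a curvature condition covering both Riemannian and sub-Riemannian spaces.

Rectifiability was proved by Cheeger and Colding [8] for Ricci limits and by Mondino and Naber [18] for $\mathrm{RCD}(\kappa,N)$ spaces. Absolute continuity of the measure rests on the theorem of De Philippis and Rindler [9]; see [13, 14]. Carron, Mondello and Tewodrose [7] extended the theory to Kato bounds on the Ricci curvature, and [6] extends their time-change method to tamed spaces.

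These arguments depend on a Bochner inequality and ultimately on a splitting theorem. Neither is available for a fixed $K>1$. In the RCD case they also give $(1+\varepsilon)$-bi-Lipschitz charts, which we do not claim.

Our proof runs as follows. At a typical point there are coordinates $u$ that carry the diffusion to an approximate Brownian motion. The inequality (G) then says that derivatives almost commute with $P_t$ (Section 3). Below the threshold, no function of the diffusion can resemble a Lévy area (Section 4); this step adapts the test function of [10, 11]. An iteration in the style of Campanato, with dimension-free constants, improves almost commutation to exact commutation in the blow-up (Section 5). This forces $u$ to be bi-Lipschitz on large sets (Section 6).

## 2. Elementary properties

In this section we assume (G) with any constant, and all times are at most $t_0$. Differentiating along the semigroup gives
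$$P_t(fg)-P_tf\,P_tg=\int_0^tP_s\langle\nabla P_{t-s}f,\nabla P_{t-s}g\rangle\,ds. \tag{2.1}$$
Writing $\operatorname{Var}_tf=P_t(f^2)-(P_tf)^2$, we obtain the familiar inequalities
$$t|\nabla P_tg|^2\le K^2\operatorname{Var}_tg,\qquad \operatorname{Var}_tf\le K^2t\,P_t|\nabla f|^2. \tag{2.2}$$
By cutting off, (G) and these formulas extend to bounded Lipschitz $f$ and bounded measurable $g$.

Thus $P_tg$ is Lipschitz, and we always use this version. For every $x$ we have $P_tg(x)=\int g\,d\mu_t^x$ with a probability measure $\mu_t^x\ll m$. For bounded Lipschitz $f$, the functions $P_tf$ are uniformly Lipschitz, so $P_tf\to f$ everywhere as $t\to0$.

The first lemma is the standard logarithmic Harnack argument (see [3, §5.6]).

**Lemma 2.1.** *If $0\le g\le1$ and $\eta>0$, then*
$$P_tg(y)\log(1+1/\eta)\le\log\big(1+P_tg(x)/\eta\big)+K^2d(x,y)^2/t .$$

*Proof.* Put $h_s=\log(\eta+P_{t-s}g)$, $\Phi_s=P_sh_s$ and $Q_s=P_s|\nabla h_s|^2$. Then $\partial_s\Phi_s=-Q_s/2$ and $|\nabla\Phi_s|\le K\sqrt{Q_s}$. For $s\in[t/4,3t/4]$, the functions $Q_s$ are uniformly bounded and Lipschitz. Along a curve $\gamma$ of speed $v$ we therefore have $\frac d{ds}\Phi_s(\gamma_s)\le K^2v^2/2$.

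Taking almost shortest curves gives $\Phi_{3t/4}(y)\le\Phi_{t/4}(x)+K^2d(x,y)^2/t$. By Jensen's inequality,
$$P_t\log(\eta+g)(y)\le\log(\eta+P_tg(x))+K^2d(x,y)^2/t.$$
Now use $\log(1+g/\eta)\ge g\log(1+1/\eta)$. ∎

**Notation.** Let $\mathcal W(\mu,\nu)$ be the supremum of $|\int f\,d\mu-\int f\,d\nu|$ over bounded 1-Lipschitz $f$. Let $\phi(x,t)$ be the supremum of $|P_tf(x)-f(x)|$ over the same class. A time is **dyadic** if it has the form $2^{-j}$.

**Lemma 2.2.** *If $X$ has finite dimension, then for almost every $x$ the lower limit of $\phi(x,t)/\sqrt t$, as $t\to0$ through dyadic times, is finite.*

*Proof.* Let the dimension be at most $n$. For a finite partition $(A_j)$ of $X$, put $\pi_j=P_r1_{A_j}$. By (2.2),
$$\Big|\sum c_j\nabla\pi_j\Big|^2\le \frac{K^2}r\sum c_j^2\pi_j .$$
So the Gram matrix of the vectors $\nabla\pi_j/\sqrt{\pi_j+\eta}$ has norm at most $K^2/r$. Its rank is at most $n$, so its trace is at most $K^2n/r$.

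Differentiate $\sum(\pi_j+\eta)\log(\pi_j+\eta)$ along the semigroup as in (2.1), let $\eta\to0$, and refine the partition. This bounds the mean relative entropy:
$$\int\operatorname{Ent}(\mu_t^z\,|\,\mu_{t+s}^x)\,\mu_s^x(dz)\le K^2ns/2t .$$

The Poincaré inequality in (2.2) implies $\int e^{(f-P_tf(x))/K\sqrt t}\,d\mu_t^x\le3$ for 1-Lipschitz $f$ [3, §4.4]. The variational formula for entropy now gives, with $C=C(n,K)$,
$$\int\mathcal W(\mu_t^z,\mu_{t+s}^x)\,\mu_s^x(dz)\le C\sqrt t,\qquad s\le t. \tag{2.3}$$

Let $B$ be an open ball. Integrate
$$\mathcal W(\mu_{2t}^x,\mu_t^x)\le\mathcal W(\mu_{2t}^x,\mu_{3t/2}^z)+\mathcal W(\mu_{3t/2}^z,\mu_t^x)$$
over $B\times B$ against the symmetric measure $m(dx)\mu_{t/2}^x(dz)$. Applying (2.3) once from $x$ and once from $z$, we get
$$\int_B\mathcal W(\mu_{2t}^x,\mu_t^x)\,P_{t/2}1_B(x)\,m(dx)\le Cm(B)\sqrt t.$$

The sets $B_j=\{x\in B:P_s1_B(x)\ge\frac12\text{ for all }s\le1/j\}$ exhaust $B$. Summing over dyadic times gives $\int_{B_j}\phi(x,t)\,dm\le Cm(B)\sqrt t$ for small dyadic $t$. Fatou's lemma finishes the proof. ∎

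A **chart** is a Borel set $U$ together with a bounded Lipschitz map $u=(u_1,\dots,u_\ell)$ such that:

- each $u_i$ lies in the domain of $\Delta$, and $\Delta u_i$ is bounded;
- the matrix $\mathsf g=(\langle\nabla u_i,\nabla u_j\rangle)$ is invertible on $U$;
- every $\nabla f$ lies in the span of the $\nabla u_i$ almost everywhere on $U$.

We allow $\ell=0$. A point $x\in U$ is **good** if $P_t\big(1_{X\setminus U}+|\mathsf g-\mathsf g(x)|\big)(x)\to0$ as $t\to0$.

**Lemma 2.3.** *The dimension of $X$ is at most its Hausdorff dimension. If it is finite, countably many charts cover almost all of $X$. In each chart, almost every point is good and $u_\#(m|_U)\ll\mathcal L^\ell$.*

*Proof.* Bounded Lipschitz functions with bounded Laplacian are dense in $\mathcal F$, since they include $s^{-1}\int_s^{2s}P_rg\,dr$ for bounded $g\in\mathcal F$. Take a countable dense family of them. Choosing at each point a maximal subfamily with independent gradients produces the charts.

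Stein's maximal theorem [20, Ch. III] gives $P_tg\to g$ almost everywhere for $g\in L^2$, and hence by localization for bounded $g$. Applying this to $1_{X\setminus U}+|\mathsf g-q|$ for rational matrices $q$ shows that almost every point of $U$ is good.

For absolute continuity we argue as in [13, 14]. We use [9, Corollary 1.12]: if $T_1,\dots,T_\ell$ are vector measures on $\mathbb R^\ell$ whose divergences are measures, $\nu\ll|T_i|$ for each $i$, and the directions of the $T_i$ span $\mathbb R^\ell$ at $\nu$-almost every point, then $\nu\ll\mathcal L^\ell$.

Let $\chi\ge0$ be Lipschitz with bounded support. The measure $T_i=u_\#(\chi\,\mathsf ge_i\,m)$ has divergence $u_\#\big((\chi\Delta u_i+\langle\nabla\chi,\nabla u_i\rangle)m\big)$. The density of $(T_i)$ with respect to $u_\#(\chi m)$ is the conditional expectation of $\mathsf g\ge0$ given $u$. It is positive definite almost everywhere for $\nu=u_\#(\chi1_{\{\det\mathsf g>0\}}m)$. Hence $\nu\ll\mathcal L^\ell$.

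This argument applies to any $\ell$ members of the dense family. If their gradients are independent on a set of positive measure, then $\mathcal L^\ell(u(X))>0$, so $\ell\le\dim_HX$. ∎

## 3. Blow-up

Let $X$ have dimension at most $n$, and write $K^2=1+\delta$ with $\delta>0$. Fix a chart of dimension $\ell\le n$ and a good point $x_0$. Replace $u$ by $\bar u=\mathsf g(x_0)^{-1/2}(u-u(x_0))$.

Given $r_k\downarrow0$, replace $d,\nabla,P_t,\bar u$ by $d/r_k,\ r_k\nabla,\ P_{r_k^2t},\ \bar u/r_k$. We call the rescaled objects $d,\nabla,P_t,u$ and suppress $k$. For large $k$, (G) holds on any fixed time interval. Moreover $|\nabla u|$ is uniformly bounded and $\|\Delta u\|_\infty\to0$.

**Notation.** A function now means a sequence, indexed by $k$, of bounded functions.

- $g$ is **tempered** if $|g|\le C(1+|u|)^C$ with $C$ independent of $k$.
- $\mathcal C$ is the class of Lipschitz $f$ for which $f$ and $|\nabla f|$ are tempered.
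- A tempered $g$ is **negligible** if $P_s|g|\to0$ uniformly on $B(x_0,R)$ as $k\to\infty$, for all $s,R>0$.
- $g\approx h$ means that $g-h$ is negligible, and $g\preceq h$ means that $(g-h)_+$ is negligible.
- $D_if=\langle\nabla u_i,\nabla f\rangle$. For vector-valued $F$, the matrix $DF$ has rows $DF_j$. Matrices carry the Hilbert–Schmidt norm.

Let $(\xi_t)$ be the Markov process with kernels $\mu_t^x$, started at $y$, and put $W_t=u(\xi_t)-u(y)$. We write $\mathbb E$ for its expectation and $\|Y\|=(\mathbb E|Y|^2)^{1/2}$. Both are functions of $y$.

The chain rule gives $\Delta(1+|u-b|^2)^N\le C_N(1+|u-b|^2)^N$. Hence all moments of $W_t$ are bounded, uniformly in $y$, $k$ and bounded $t$. So $P_t$ preserves tempered and negligible functions. By (2.2), the same is true of $g\mapsto|\nabla P_tg|$, with a factor $t^{-1/2}$.

By Hölder's inequality, negligible functions remain negligible when multiplied by tempered functions or when their absolute values are raised to a positive power. By dominated convergence, our relations may be integrated in time. Also, $g\preceq\eta$ for every constant $\eta>0$ implies $g\preceq0$.

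Since $x_0$ is good, Lemma 2.1 shows that $1_{X\setminus U}+|\mathsf g-I|$ is negligible. Therefore
$$Du\approx I,\qquad\langle\nabla f,\nabla g\rangle\approx Df\cdot Dg\quad(f,g\in\mathcal C). \tag{3.1}$$

**Lemma 3.1.** *Suppose that $g(c,\cdot)$, $c\in\mathbb R^N$, and its local Lipschitz constant in $c$ are bounded by $C(1+|c|+|u|)^C$. If $g(c,\cdot)\preceq0$ for each fixed $c$, then there is a single negligible $\epsilon$ with $g(c,\cdot)\le(1+|c|)^{C+1}\epsilon$ for all $c$.*

*Proof.* Let $\epsilon=\sup_c(1+|c|)^{-C-1}g(c,\cdot)_+$. A fine finite net in a large ball bounds $\epsilon$ by a finite sum of negligible functions, plus an arbitrarily small multiple of $(1+|u|)^C$. ∎

We may therefore **freeze parameters**. That is, we apply a relation to a test function containing finitely many constants, and afterwards substitute tempered functions of $y$ for those constants. When a relation is used at the point $\xi_s$, the parameters may depend on both $y$ and $\xi_s$.

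**Lemma 3.2.** *Let $q$ be a smooth function on $\mathbb R^\ell$ all of whose derivatives grow polynomially, and let $q_t$ be its Euclidean heat flow. Then $P_t(q(u))-q_t(u)\to0$ uniformly on balls, and*
$$P_t(q(u))\approx q_t(u),\qquad DP_t(q(u))\approx(\nabla q_t)(u).$$

*Proof.* The chain rule gives $P_t(q(u))-q_t(u)=\int_0^tP_s\epsilon_s\,ds$, where
$$2\epsilon_s=\operatorname{tr}\big[(\mathsf g-I)\nabla^2q_{t-s}(u)\big]+\Delta u\cdot\nabla q_{t-s}(u)\approx0.$$
For the gradient use $|\nabla P_s\epsilon_s|\le Ks^{-1/2}(P_s\epsilon_s^2)^{1/2}$. ∎

In particular, up to negligible errors we may compute with $W$ as with a standard Brownian motion.

**Lemma 3.3.** *For $f\in\mathcal C$,*
$$|DP_tf-P_tDf|\preceq\sqrt\delta\,\|Df(\xi_t)-P_tDf\|\le\sqrt\delta\,\|Df(\xi_t)\|.$$

*Proof.* Put $c=DP_tf-P_tDf$ and $V=\|Df(\xi_t)-P_tDf\|^2$. Applying (G) to $f-a\cdot u$ gives
$$|DP_tf-a|^2\preceq(1+\delta)\big(|P_tDf-a|^2+V\big).$$
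Freeze $a=P_tDf-c/\delta$. The inequality becomes $|c|^2\preceq\delta V$. ∎

## 4. Lévy area

In Sections 4 and 5, $C$ denotes an *absolute* constant. The negligible errors may depend on everything. Put
$$\lambda_n^2=(1+n^{-1/2})\big(\tfrac32n+2\big).$$
For a large absolute constant $C_*$, to be fixed below, define $\delta=\delta_n>0$ by
$$\lambda_n\sqrt\delta+\kappa=2,\qquad\kappa=C_*\delta^{1/27}. \tag{4.1}$$
Then $\delta<1$ and $n\delta<8/3$, and $\delta_n$ has the asymptotics stated in Theorem 1.5. Through Section 6 we assume (G) with $K^2=1+\delta$.

Write $H^-=(H-H^T)/2$. A function whose derivative is close to $H^-W$ behaves like a Lévy area. The next result excludes such functions.

**Proposition 4.1.** *There is $M=C\kappa^{-3/2}\ge1$ such that, for all $f\in\mathcal C$, $a\in\mathbb R^\ell$, $H\in\mathbb R^{\ell\times\ell}$ and $t>0$,*
$$\sqrt t\,|H^-|\preceq M\,\|Df(\xi_t)-a-HW_t\|.$$

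*Proof.* Replacing $r_k$ by $r_k\sqrt t$, we may take $t=1$. Put $A=H^-$ and $w=u-b$. Subtract $c+a\cdot w+\frac12w\cdot Hw$ from $f$. Freeze $b=u(y)$, and freeze $c$ so that $\mathbb Ef(\xi_1)=0$. We must show that $|A|\preceq M\eta$, where
$$\eta=\|Df(\xi_1)-AW_1\|.$$

Put $f_s=P_{1-s}f$ and $\eta'=2\eta+\sqrt\delta|A|$. Condition at time $s$ and apply Lemma 3.3 at $\xi_s$. This gives the first of the following bounds, and (2.1) then gives the second:
$$\|Df_s(\xi_s)-AW_s\|\preceq\eta',\qquad\|f(\xi_1)\|\preceq|A|/\sqrt2+\eta'. \tag{4.2}$$

Let $0<\beta\le1$. We shall apply Lemma 3.3 to the vector $F=vf$, where
$$v_j=\beta^{-1}\sin(\beta w_j),\qquad c_j=\cos(\beta w_j).$$
Note that $DF_j\approx c_jfe_j+v_jDf$. We estimate the three quantities in that lemma in turn.

*The gradient of the mean.* By (2.1),
$$P_1F=P_1v\,P_1f+\int_0^1P_s\psi_s\,ds,\qquad\psi_{s,j}=\langle\nabla P_{1-s}v_j,\nabla f_s\rangle\approx e^{-\beta^2(1-s)/2}c_jD_jf_s .$$
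After freezing, $P_1f=0$ and $P_1v\approx0$, so the product contributes a negligible gradient. We have
$$|1-e^{-\beta^2(1-s)/2}c_j|\le\beta^2(1+w_j^2)/2 .$$
For Gaussian $W$, the variables $W^j$ and $(AW)_j$ are independent, since $A_{jj}=0$. Hence (4.2) gives $\|\psi_s(\xi_s)-AW_s\|\preceq\eta'+2\beta^2|A|$.

Now $DP_s(Aw)\approx A$. Apply the first inequality of (2.2) to $\psi_s-Aw$ and integrate the factor $s^{-1/2}$. We find
$$|DP_1F-A|\preceq C(\eta'+\beta^2|A|). \tag{4.3}$$

*The mean of the gradient.* At time 1 the $v_j$ are asymptotically orthogonal, with norms at most 1. The $c_j-\mathbb Ec_j$ are asymptotically orthogonal, with norms at most $\beta^2$. Also
$$\mathbb E\big[v_j(\xi_1)(AW_1)_i\big]\approx e^{-\beta^2/2}A_{ij}=-e^{-\beta^2/2}A_{ji}.$$
Bessel's inequality, applied to $f(\xi_1)$ and to $Df(\xi_1)-AW_1$, gives
$$|P_1DF+A|\preceq\beta^2\|f(\xi_1)\|+\eta+\beta^2|A|\preceq C(\eta'+\beta^2|A|). \tag{4.4}$$

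*The norm of the gradient.* Pointwise,
$$|DF|^2\preceq nf^2+2|f||v||Df|+|v|^2|Df|^2\le(1+n^{-1/2})\big(nf^2+|v|^2|Df|^2\big).$$
We have $|v|\le\min(|w|,\sqrt n/\beta)$ and $\mathbb E|W_1|^2|AW_1|^2\approx(\ell+2)|A|^2$. Therefore
$$\big\|(|v||Df|)(\xi_1)\big\|\preceq\sqrt{n+2}\,|A|+\sqrt n\,\eta/\beta.$$
Together with (4.2), this yields
$$\|DF(\xi_1)\|\preceq\lambda_n|A|+C\sqrt n\,(\eta'+\eta/\beta). \tag{4.5}$$

Insert (4.3)–(4.5) into Lemma 3.3, summed in squares over the components of $F$. Since $n\delta<8/3$,
$$2|A|\preceq\lambda_n\sqrt\delta\,|A|+C_1(\beta^2+\sqrt\delta)|A|+C_1\eta/\beta$$
with an absolute $C_1\ge1$. Take $C_*\ge4C_1$ and $\beta^2=\kappa/4C_1$. By (4.1), $\frac\kappa2|A|\preceq C_1\eta/\beta$. ∎

## 5. Polynomial approximation

**Notation.** For $p\in\{-1,0,1,2\}$, let $\mathcal V_p$ be the space of polynomial vector fields on $\mathbb R^\ell$ of degree at most $p$, with $\mathcal V_{-1}=\{0\}$. For $f\in\mathcal C$ put
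$$\tilde e_p(f,t)=\inf_{Q\in\mathcal V_p}\|Df(\xi_t)-Q(W_t)\|.$$
Let $e_p(f,t)$ be the same infimum taken over the *gradient* fields in $\mathcal V_p$. For vector-valued $f$ we add the squares over components.

Up to a negligible error, these infima are attained with tempered coefficients. Indeed, use least squares where the moment matrix of $W_t$ is at least half the Gaussian one. The remaining set has negligible indicator.

**Lemma 5.1.** *We have $e_0=\tilde e_0$, $\ e_1\preceq2M\tilde e_1$ and $e_2\preceq9M^2\tilde e_2$.*

*Proof.* The first statement is trivial. The second follows from Proposition 4.1, because $a+(H-H^-)x$ is a gradient field.

For the third, take $t=1$ and let $\gamma$ be the standard Gaussian measure. Choose an optimal $Q\in\mathcal V_2$. By subtracting from $f$ a cubic polynomial in $u-u(y)$, we may assume that $Q$ is orthogonal in $L^2(\gamma)$ to the gradient fields in $\mathcal V_2$. With $\eta=\|Df(\xi_1)-Q(W_1)\|$, it suffices to show $\|Q\|_\gamma\preceq8M^2\eta$.

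The cubic polynomial $x\cdot Q-\operatorname{div}Q$ is orthogonal to every cubic polynomial, so it vanishes. Gaussian integration by parts gives
$$0=\int(x\cdot Q-\operatorname{div}Q)^2d\gamma=\int\Big(|Q|^2+\operatorname{tr}\big[(\nabla Q)^2\big]\Big)d\gamma .$$
Since $\operatorname{tr}H^2\ge-|H^-|^2$, we get $\|Q\|_\gamma\le\|(\nabla Q)^-\|_\gamma$.

Let $\tau=(4M)^{-2}$ and $W'=W_1-W_{1-\tau}$. Expand
$$Q(W_1)=a+HW'+Z,\qquad H=\nabla Q(W_{1-\tau}),$$
where $a$ depends only on $y$ and $W_{1-\tau}$, and $Z$ is the second-order Hermite term in $W'$. Then $\|Z\|\preceq\tau\|Q\|_\gamma$. Since $\nabla Q$ is affine,
$$\sqrt{1-\tau}\,\|Q\|_\gamma\le\sqrt{1-\tau}\,\|(\nabla Q)^-\|_\gamma\preceq\|H^-\|.$$

Apply Proposition 4.1 at the point $\xi_{1-\tau}$, over time $\tau$, and take $L^2$ norms. This gives
$$\frac3{16M}\|Q\|_\gamma\preceq\sqrt\tau\,\|H^-\|\preceq M\big(\eta+\tau\|Q\|_\gamma\big)=M\eta+\frac1{16M}\|Q\|_\gamma ,$$
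as required. ∎

**Lemma 5.2.** *Let $M_{-1}=M_0=1$, $M_1=M$ and $M_2=M^3$. For $f\in\mathcal C$ and $0<s\le t$,*
$$e_p(P_{t-s}f,s)\preceq CM_p\Big(\sqrt\delta+(s/t)^{(p+1)/2}\Big)\|Df(\xi_t)\|.$$

*Proof.* Take $t=1$. If $p=-1$ or $s>1/2$, the claim follows from (G). Otherwise we use induction on $p$.

Put $h=P_{1/2}Df$ and $g=P_{1/2-s}h=P_{1-s}Df$. By (2.2) and Lemma 3.3,
$$\|Dh(\xi_{1/2})\|\preceq C\|Df(\xi_1)\|,\qquad\|(DP_{1-s}f-g)(\xi_s)\|\preceq\sqrt\delta\,\|Df(\xi_1)\|.$$
Subtract a polynomial of degree at most $p$ from each component of $g$, and apply the second inequality of (2.2). We obtain
$$\tilde e_p(P_{1-s}f,s)\preceq\sqrt\delta\,\|Df(\xi_1)\|+K\sqrt s\;e_{p-1}(g,s).$$
The induction hypothesis, applied to $h$ at time $1/2$, gives
$$e_{p-1}(g,s)\preceq CM_{p-1}\big(\sqrt\delta+s^{p/2}\big)\|Df(\xi_1)\|.$$
Lemma 5.1 completes the step. ∎

**Proposition 5.3.** *If $g$ is uniformly bounded and $s,T>0$, then $DP_{s+T}g\approx P_sDP_Tg$.*

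*Proof.* By Lemma 3.2, subtracting a cubic polynomial in $u$ from $f$ changes $e_2(P_{t-s}f,s)$ and $DP_tf-P_tDf$ only negligibly. So $\|Df(\xi_t)\|$ may be replaced by $e_2(f,t)$, both in Lemma 3.3 and in the case $p=2$ of Lemma 5.2.

Put $\theta=\delta^{1/3}$. Then
$$e_2(P_{t-\theta t}f,\theta t)\preceq CM^3\delta^{1/6}\,\theta\,e_2(f,t).$$
By (4.1), $M^3\delta^{1/6}\le CC_*^{-9/2}$. We now fix $C_*$ so large that the coefficient of $e_2(f,t)$ is at most $\theta/2$. Iterating,
$$e_2(P_{t-\theta^jt}f,\theta^jt)\preceq(\theta/2)^je_2(f,t). \tag{5.1}$$

Let $T'\ge T$ and let $\tau$ be small. Take the largest $j$ for which $t=\theta^{-j}\tau\le T/2$, and apply (5.1) to $f=P_{T'-t+\tau}g$. Since $|\nabla f|\le K\|g\|_\infty\sqrt{2/T}$, we find
$$|(DP_\tau-P_\tau D)P_{T'}g|\preceq\sqrt\delta\;e_2(P_{T'}g,\tau)\preceq\tau\,\omega(\tau).$$
Here $\omega(\tau)$ is a number independent of $T'$, and $\omega(\tau)\to0$ as $\tau\to0$.

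Finally, with $\tau=s/N$,
$$DP_s-P_sD=\sum_{i=0}^{N-1}P_{i\tau}(DP_\tau-P_\tau D)P_{s-(i+1)\tau}.$$
Hence $|DP_{s+T}g-P_sDP_Tg|\preceq s\,\omega(s/N)$ for every $N$. ∎

## 6. Proof of rectifiability

Constants may now depend on $n$ and on the chart. On $\mathbb R^\ell$, the gradient of the heat semigroup is a covariance with the coordinates. We first recover this formula in the blow-up. Define
$$\mathcal Tg=\nabla P_1g-\sum_ia_i\nabla u_i,\qquad a=P_1(ug)-u\,P_1g=\mathbb E[W_1g(\xi_1)].$$
The operator $\mathcal T$ is linear, and $|\mathcal Tg|\le C\|g\|_\infty$.

**Lemma 6.1.** *If $g$ is uniformly bounded, then $|\mathcal Tg|\to0$ in $L^\infty(B(x_0,R))$ for every $R$.*

*Proof.* Here $o(1)$ is uniform on balls. Put $G_s=DP_{1-s}g(\xi_s)$. For $0<s<s'<1$, Proposition 5.3 gives
$$DP_{1-s}g\approx P_{s'-s}DP_{1-s'}g.$$
Hence $\mathbb EG_s=\mathbb EG_{s'}+o(1)$. When $s'=1/2$ and $s\le1/4$, the right side above is uniformly Lipschitz. So (2.2) gives $\|G_s-\mathbb EG_s\|\le C\sqrt s+o(1)$.

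Since $\|\Delta u\|_\infty\to0$, both $P_ru-u$ and its gradient tend to zero uniformly for $r\le1$. Thus (2.1) gives $a=\int_0^1\mathbb EG_s\,ds+o(1)$. Applying (G) at time $s$ to $P_{1-s}g-a\cdot u$, with $a$ frozen, we obtain
$$|\mathcal Tg|\le K\|G_s-a\|+o(1)\le C\sqrt s+o(1).$$
Let $s\to0$. ∎

The next statement concerns the original, unscaled space. Put $L=3\sqrt n$ and $\Lambda=4Ke^{L^2}$. It is essential that $\Lambda$ does not depend on $R$.

**Proposition 6.2.** *Let $x_0$ be good and let $R>0$. For all sufficiently small $t$, we have $\mu_t^{x_0}(|\bar u|>L\sqrt t)\le1/8$, and*
$$d(x_0,y)\le R\sqrt t\ \text{ and }\ |\bar u(y)|\le L\sqrt t\quad\Longrightarrow\quad\mathcal W(\mu_t^{x_0},\mu_t^y)\le\Lambda\sqrt t .$$

*Proof.* It suffices to argue along an arbitrary sequence $t=r_k^2$, with arbitrary admissible points $y=y_k$ and bounded 1-Lipschitz functions $f=f_k$. Rescale as in Section 3. By Lemma 3.2, $P_1|u|^2(x_0)\to\ell\le n$, which gives the first claim.

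Let $E=\{|u|\le L,\ |f-P_1f(x_0)|\le2K\}$. By (2.2), $\mu_1^{x_0}(E)\ge5/8$ for large $k$. Define
$$\Psi(x)=\int_Ee^{|u(x)|^2/2-u(x)\cdot u(z)}\,\mu_1^x(dz).$$
Expanding the exponential and differentiating term by term, we get
$$\Psi=e^{|u|^2/2}\sum_\alpha\frac{(-u)^\alpha}{\alpha!}P_1(u^\alpha1_E),\qquad\nabla\Psi=e^{|u|^2/2}\sum_\alpha\frac{(-u)^\alpha}{\alpha!}\mathcal T(u^\alpha1_E).$$
Since $|u^\alpha1_E|\le L^{|\alpha|}$, both series converge on balls, uniformly in $k$. By Lemma 6.1, $|\nabla\Psi|\to0$ uniformly on balls.

As $X$ is a length space, $\Psi(y)-\Psi(x_0)\to0$. Now $\Psi(x_0)=\mu_1^{x_0}(E)$ and $\Psi(y)\le e^{2L^2}\mu_1^y(E)$. So $\mu_1^y(E)\ge\frac12e^{-2L^2}$ for large $k$. Since $\operatorname{Var}_1f(y)\le K^2$, Chebyshev's inequality gives
$$|P_1f(y)-P_1f(x_0)|\le2K+\sqrt2Ke^{L^2}<\Lambda. \qquad∎$$

*Proof of Theorem 1.5.* We first show that for almost every $x$ there is $N$ such that
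$$\phi(x,t)\le N\sqrt t\quad\text{for all sufficiently small dyadic }t. \tag{6.1}$$
Let $x$ be a good point at which the conclusion of Lemma 2.2 holds. Choose $N$ larger than the lower limit in that lemma, and larger than $(\Lambda+2K^2)/(\sqrt2-1)$.

Suppose that $\phi(x,t)\le N\sqrt t$, and that $t$ is small enough for Proposition 6.2 to apply at $x$ with $R=4N$. Let $f$ be bounded and 1-Lipschitz. Consider the conditions
$$d(x,y)\le4N\sqrt t,\qquad|\bar u(y)|\le L\sqrt t,\qquad|P_tf(y)-P_{2t}f(x)|\le2K^2\sqrt t.$$
By Markov's inequality, Proposition 6.2 and (2.2), they fail on sets of $\mu_t^x$-measure at most $1/4$, $1/8$ and $1/4$ respectively. So some $y$ satisfies all three, and
$$|P_{2t}f(x)-P_tf(x)|\le(\Lambda+2K^2)\sqrt t .$$
Hence $\phi(x,2t)\le N\sqrt{2t}$. This induction can be started at arbitrarily small dyadic times, which proves (6.1).

The closed sets
$$E_N=\{x:\phi(x,t)\le N\sqrt t\text{ for all dyadic }t\le t_0/N\},\qquad N\in\mathbb N,$$
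therefore cover almost all of $X$. Fix a chart $(U,u)$ and a good point $x\in U\cap E_N$. Put $R=2(2N+\Lambda+1)$. For $y\in E_N\setminus\{x\}$ close to $x$, choose a dyadic $t$ with $R\sqrt t/2\le d(x,y)\le R\sqrt t$.

If $|\bar u(y)|\le L\sqrt t$, then Proposition 6.2 gives
$$d(x,y)\le\phi(x,t)+\mathcal W(\mu_t^x,\mu_t^y)+\phi(y,t)\le(2N+\Lambda)\sqrt t,$$
which is impossible. Thus $|\bar u(y)|\ge L\,d(x,y)/R$.

It follows that $x$ belongs to one of the closed sets
$$E_{N,i}=\{x\in E_N:|u(y)-u(x)|\ge d(x,y)/i\text{ for all }y\in E_N\cap B(x,1/i)\}.$$
Divide $U\cap E_{N,i}$ into countably many Borel sets of diameter less than $1/i$. The map $u$ is bi-Lipschitz on each of them.

Finally, $u$ sends $\mathcal H^\ell$-null sets to $\mathcal L^\ell$-null sets. So $m|_U\ll\mathcal H^\ell$ by Lemma 2.3. ∎

## 7. The optimal constant $K$

*Proof of Theorem 1.6.* The lower bounds follow from Theorem 1.5 and Lemma 2.3. The group $\mathbb H_{n/2}$ is not rectifiable, and it has dimension $n$ and Hausdorff dimension $n+2$. So it suffices to show that its best constant $K$, which is finite by [12], satisfies $K^2\le1+\frac8{3n}+o(\frac1n)$.

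Write $A=J/\sqrt n$, with $(Jx)_1=-x_2$. Let $\mathbb E$ and $\|\cdot\|$ refer to the heat kernel measure at time 1 from the identity. By translations, dilations and unitary rotations, it is enough to estimate $X_1P_1f(0)$.

The right-invariant field $X_1+2n^{-1/2}x_2\partial_z$ commutes with $P_1$. Hence
$$X_1P_1f(0)=\mathbb EX_1f+2n^{-1/2}\Theta(f),\qquad\Theta(f)=\mathbb E[x_2\partial_zf]. \tag{7.1}$$

On functions radial in $x$, the sublaplacian is $\Delta_x+n^{-1}|x|^2\partial_z^2$. So $(x,z)$ has the law of $(B_1,\sigma\zeta)$, where $B$ is a Brownian motion in $\mathbb R^n$, $\zeta$ is an independent standard Gaussian, and $\sigma^2=n^{-1}\int_0^1|B_s|^2ds$.

As $n\to\infty$, we have $\sigma^2\to\frac12$, $|Ax|^2\to1$ and $(Ax)_2\to0$ in every $L^p$. The negative moments of $\sigma$ stay bounded, since $\sigma^2\ge n^{-1}|\int_0^1B_s\,ds|^2$.

Let $\dot\sigma$ be the derivative of $\sigma$ under the shift $B_s\mapsto B_s+\varepsilon se_2$, so that $|\dot\sigma|\le n^{-1/2}$. We integrate by parts in $\zeta$, along this shift, and along the rotation $Ax\cdot\nabla_x$. This gives
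$$\begin{aligned}\Theta(f)&=\mathbb E\big[x_2z\sigma^{-2}f\big],\\ \mathbb E[zX_2f]&=\mathbb E\big[\big(x_2z+(\zeta^2-1)((Ax)_2-\zeta\dot\sigma)\big)f\big],\\ \mathbb E[x_2Ax\cdot\nabla f]&=\mathbb E\big[\big(x_2z|Ax|^2\sigma^{-2}-(Ax)_2\big)f\big].\end{aligned}$$
Up to $o(1)$ in $L^2$, the three multipliers of $f$ are $2x_2z$, $x_2z$ and $2x_2z$. Put $V=\frac23(ze_2+x_2Ax)$. Then
$$|\Theta(f)-\mathbb E[V\cdot\nabla f]|\le o(1)\|f\|,\qquad\|V\|^2\to\tfrac49\big(\tfrac12+1\big)=\tfrac23.$$
Subtracting the mean of $f$ and using (2.2), we obtain $|\Theta(f)|\le\rho\|\nabla f\|$ with $\rho=\sqrt{2/3}+o(1)K$.

Let $\alpha=\mathbb EX_1f$. Since $\Theta(x_1)=0$, we may apply this bound to $f-\alpha x_1$, which gives $|\Theta(f)|^2\le\rho^2(\|\nabla f\|^2-\alpha^2)$. By (7.1) and the Cauchy–Schwarz inequality,
$$K^2\le1+4\rho^2/n.$$
This shows first that $K$ is bounded as $n\to\infty$, and then that $K^2\le1+\frac8{3n}+o(\frac1n)$. ∎

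## 8. Consequences

Since $\inf_nn\delta_n>0$, Theorem 1.5 and Lemma 2.3 give the general form of the jump seen in Example 1.2.

**Corollary 8.1.** *There is an absolute constant $c>0$ with the following property. Let $X$ be a non-rectifiable diffusion space of finite Hausdorff dimension $Q$, and let $K(t)$ be the best constant at time $t$, either in (G) or in $|\nabla P_tf|\le KP_t|\nabla f|$. Then*
$$\limsup_{t\to0}K(t)\ge1+c/Q.$$

In particular, continuity of the best constant at $t=0$ implies rectifiability in finite dimension. This recovers the rectifiability of Ricci limits and of $\mathrm{RCD}(\kappa,N)$ spaces without the splitting theorem.

**Corollary 8.2.** *If $m$ is Ahlfors $Q$-regular and (G) holds with $K<1+c/Q$, then $Q$ is an integer and $X$ is $Q$-rectifiable.*

*Proof.* By Corollary 8.1, $X$ is rectifiable. A piece of positive measure has Hausdorff dimension $Q$. It also embeds bi-Lipschitzly in some $\mathbb R^\ell$ and has positive $\mathcal H^\ell$-measure. Hence $Q=\ell$. ∎
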